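\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\vE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Ball}{\operatorname{Ball}}

\begin{document}

\title{Small scale concentration of eigenfunctions on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

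\begin{abstract}
We ask how much of the $L^2$ mass of a Laplace eigenfunction on the flat torus can lie in a small set. In dimension three we show that every normalized eigenfunction with eigenvalue $\lambda$ has $L^6$ norm $O(\lambda^\eps)$. This is the three-dimensional case of Bourgain's discrete restriction conjecture for the sphere. It gives the optimal bound for the mass of an arbitrary measurable set.

We also prove the conjecture of Bourgain and Rudnick on lattice points in spherical caps. In dimensions three and four we deduce sharp bounds for the mass in balls, at all scales down to the Planck scale. The arithmetic input is Vojta's height inequality, recently proved by OpenAI.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Small scale equidistribution and its failure}
Let $\TT^d=\R^d/2\pi\Z^d$, with volume form $\dvol$ of total mass one. A normalized eigenfunction of $-\Delta$ with eigenvalue $\lambda\ge1$ is a sum
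\[
\psi(x)=\sum_{\mu\in\vE_\lambda}c(\mu)e^{i\mu\cdot x},\qquad \sum_{\mu}|c(\mu)|^2=1,
\]
where $\vE_\lambda=\{\mu\in\Z^d:|\mu|^2=\lambda\}$. Berry's semiclassical eigenfunction hypothesis \cite{Berry} suggests that $|\psi|^2$ looks uniform on sets much larger than the Planck scale $\lambda^{-1/2}$. Lester and Rudnick \cite{LR} proved that almost all members of any orthonormal basis equidistribute in all balls of radius $r>\lambda^{-\frac1{2(d-1)}+o(1)}$. They also showed that individual eigenfunctions need not do so. For $d=4$ they found ``massive irregularities'', where a ball carries an unbounded multiple of its share of the mass.

This raises the question of how far the mass of an \emph{arbitrary} eigenfunction can concentrate. For $d=2$ the answer has just been found. Radomskii \cite{Radomskii} proved the bound for lattice points on short arcs that was anticipated in \cite{LR}, and L.~Zhang and W.~Zhang \cite{ZZ} proved that the eigenfunctions are bounded in every $L^p$ with $p<\infty$. In that dimension $\#\vE_\lambda\ll\lambda^\eps$, so the difficulty lies in removing a factor $\lambda^\eps$. For $d\ge3$ the multiplicities grow like a power of $\lambda$, and the exponents themselves are at stake. We determine them for all measurable sets when $d=3$, and for balls when $d=3,4$.

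Like \cite{Radomskii,ZZ}, our results rest on Vojta's height inequality \cite{Vojta}, whose proof appears in the recent preprint \cite{OAI}. We state it as Theorem~\ref{thm:vojta} and use it as a black box. All the main theorems below depend on it.

\subsection{Concentration on arbitrary sets}
Bourgain's discrete restriction conjecture (see \cite{Bourgain} and \cite[Conjecture 2.6]{BD}) states that for $d\ge3$,
\[
\|\psi\|_p\ll\lambda^\eps\qquad\text{for}\quad p\le\frac{2d}{d-2}.
\]
The decoupling theorem of Bourgain and Demeter \cite{BD} gives the range $p\le\frac{2(d+1)}{d-1}$. For $d=3$ this is $p\le4$, which also follows from the divisor bound, while the conjecture asks for $p=6$. Non-optimal bounds for the sixth moment were obtained by incidence geometry in \cite{BM,Mudgal}. We prove the conjecture in this dimension.

\begin{theorem}\label{thm:L6}
For every $\eps>0$ and every normalized eigenfunction $\psi$ on $\TT^3$ with eigenvalue $\lambda$,
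\[
\|\psi\|_{L^6(\TT^3)}\ll_\eps\lambda^\eps .
\]
Consequently $\|\psi\|_p\ll_\eps\lambda^{\frac14-\frac3{2p}+\eps}$ for $p\ge6$, and for every measurable $\Omega\subset\TT^3$,
\begin{equation}\label{eq:sets}
\int_\Omega|\psi(x)|^2\dvol(x)\ll_\eps\lambda^\eps\vol(\Omega)^{2/3}.
\end{equation}
\end{theorem}

All these exponents are optimal, see Remark~\ref{rem:sharp}. In arithmetic terms, the theorem says that for any $A\subset\vE_\lambda$ the equation $\mu_1+\mu_2+\mu_3=\mu_4+\mu_5+\mu_6$ has $O(\lambda^\eps(\#A)^3)$ solutions in $A$. We do not remove the factor $\lambda^\eps$ for $p<6$, and we do not treat the conjecture for $d\ge4$.

\subsection{Massive irregularities}
For balls one can say more than \eqref{eq:sets}. Let
\[
\mathcal M_d(\lambda,r)=\sup_{\psi,\,y}\frac1{\vol(B(y,r))}\int_{B(y,r)}|\psi(x)|^2\dvol(x),
\]
where $\psi$ runs over the normalized eigenfunctions with eigenvalue $\lambda$, and $y$ over $\TT^d$.

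\begin{theorem}\label{thm:balls}
Let $d\ge3$ and $\lambda^{-1/2}\le r\le1$. Then
\[
\mathcal M_d(\lambda,r)\ll_{d,\eps}\lambda^\eps\Big(r^{3-d}+\lambda^{-1/2}r^{1-d}\Big).
\]
If $d=3$ and $\lambda\not\equiv0,4,7\pmod8$ then, uniformly in $r$,
\[
\mathcal M_3(\lambda,r)=\lambda^{o(1)}\Big(1+\frac1{r^2\sqrt\lambda}\Big).
\]
\end{theorem}

Thus on $\TT^3$ the radius $\lambda^{-1/4}$, which by \cite{LR} is critical for the equidistribution of almost all eigenfunctions, is also critical for the concentration of all of them. Above it no eigenfunction exceeds its share of the mass by a power of $\lambda$, and below it some do. For $d=4$ and $r\le\lambda^{-1/4}$, the theorem shows that the irregularities constructed in \cite{LR} are the largest possible, up to $\lambda^\eps$.

\subsection{Lattice points in caps and bands}
We derive Theorem~\ref{thm:balls} from the following count, in which $\Ball(x,Y)$ is the Euclidean ball of radius $Y$ about $x$.

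\begin{theorem}\label{thm:caps}
Let $1\le Y\le\sqrt\lambda$.
\begin{enumerate}
\item For $d\ge3$ and any $x\in\R^d$,
\[
\#\big(\vE_\lambda\cap\Ball(x,Y)\big)\ll_{d,\eps}\lambda^\eps\,Y^{d-3}\Big(1+\frac{Y^2}{\sqrt\lambda}\Big).
\]
\item For $d=3$, any unit vector $e$ and any $t\in\R$,
\[
\#\{\mu\in\vE_\lambda:|\mu\cdot e-t|\le Y\}\ll_\eps\lambda^\eps Y .
\]
\end{enumerate}
\end{theorem}

Bourgain and Rudnick \cite[\S2]{BR} proved (i) for $d\ge5$ and conjectured it for $d=3$. For caps of the critical size $Y=\lambda^{1/4}$ in dimension three, their bound exceeds $\lambda^{1/5}$, while (i) gives $\lambda^\eps$. For $d=4$ they had $Y^{3/2}$ in place of the term $Y$. Part (ii) settles the case of geodesics in $\TT^3$ of a restriction conjecture of Huang and Zhang \cite{HZ}, where the previous bound was $\lambda^{1/3+\eps}$ \cite{HZ,ZhangZhu}.

\begin{corollary}\label{cor:geodesic}
For every geodesic segment $\gamma\subset\TT^3$ of unit length, $\int_\gamma|\psi|^2\ll_\eps\lambda^\eps$, uniformly in $\gamma$.
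\end{corollary}

\subsection{About the proofs}
In \S\ref{sec:fibres} we prove a general counting result. Suppose that the generic fibre of a polynomial map carries a volume form with logarithmic poles at infinity. Then, away from a fixed hypersurface, \emph{every} fibre has $O(H^\eps)$ integer points of size $H$ (Theorem~\ref{thm:fibres}).

For the sixth moment one would like to apply this to the threefold $x+y+z=s$, with $x,y,z$ on a sphere. This fails, since its natural volume form has a double pole. The main idea of the paper is to pass instead to long chains of relations
\[
x_{i-1}+x_i+y_i+z_i=s_i\qquad(1\le i\le k),
\]
with the ends $x_0,x_k$ held fixed. In \S\ref{sec:L6} we show that the variety of such chains does carry a logarithmic volume form, for every $k$. A set with too many six-term relations would produce too many chains once $k$ is large. Theorem~\ref{thm:caps} is proved in \S\ref{sec:caps}, by estimating an explicit volume form at every place of $\Q$.

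Several ingredients are borrowed. The use of fibre powers to obtain uniformity in families goes back to Caporaso, Harris and Mazur \cite{CHM}. Vojta's inequality was applied to blow-ups by Silverman \cite{Silverman}, and McKinnon \cite{McKinnon} counted rational points by the resulting repulsion. Logarithmic differentials on fibre powers, together with ultrafilters, are used for circles in \cite{ZZ}. Our argument for caps is a two-dimensional counterpart of the one for arcs in \cite{Radomskii}. The notion of a large set in \S\ref{sec:large} comes from Hrushovski's pseudo-finite dimension \cite{Hrushovski}. Counting paths with prescribed roots is a standard device of extremal graph theory, see \cite{BC}.

\subsection{Notation}
We write $f\ll g$ or $f=O(g)$ if $|f|\le Cg$. The constant may depend on $\eps$, on $d$, and on the fixed algebraic data in use. We put $N_\lambda=\#\vE_\lambda$. Recall that $N_\lambda\ll\lambda^{d/2-1+\eps}$ for $d\ge3$, and that $N_\lambda\gg\lambda^{d/2-1-\eps}$ if $d=3$ and $\lambda\not\equiv0,4,7\pmod 8$, if $d=4$ and $\lambda$ is odd, or if $d\ge5$ \cite[Chapter 11]{Iwaniec}.

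For $x\in\Aff^3$ the symbol $|x|^2$ means the polynomial $x\cdot x$, and $S_\lambda$ is the affine quadric $|x|^2=\lambda$. Varieties are integral, and all fields have characteristic zero. The letter $h$ denotes logarithmic Weil heights, for which we refer to \cite{BG}.

\section{Integer points on fibres}\label{sec:fibres}

\subsection{Arithmetic and geometric background}
A \emph{good compactification} of a smooth quasi-projective variety $U$ is a smooth projective variety $X\supset U$ such that $D=X\setminus U$ is a divisor with simple normal crossings. One can choose $X$ so that finitely many given morphisms from $U$ to projective varieties extend to $X$.

Over $\Q$, fix a projective model of $(X,D)$ over $\Z$. For $P\in U(\Q)$ let
\[
N_D^{(1)}(P)=\sum_{p\,:\,P\bmod p\ \in D}\log p .
\]
Changing the model changes this by $O(1)$. The following is the case of rational points over $\Q$ of \cite[Theorem A]{OAI}, which is Conjecture 2.3 of \cite{Vojta}.

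\begin{theorem}[Vojta's inequality]\label{thm:vojta}
Let $X$ be a smooth projective variety over $\Q$, $D$ a reduced divisor with simple normal crossings, $\mathcal A$ an ample line bundle, and $\eps>0$. There is a proper closed subset $Z\subset X$ containing $D$ such that for all $P\in X(\Q)\setminus Z$,
\[
h_{K_X+D}(P)\le N_D^{(1)}(P)+\eps h_{\mathcal A}(P)+O(1).
\]
\end{theorem}

Let $W$ be a quasi-projective variety, $\widetilde W\to W$ a projective resolution of singularities, and $(X,D)$ a good compactification of $\widetilde W$. A \emph{logarithmic volume form} on $W$ is a nonzero section of $K_X+D$. The space of these sections does not depend on the choices, and it commutes with extension of the ground field \cite[Chapter 11]{Iitaka}.

We need the logarithmic form of Koll\'ar's vanishing theorem \cite[Theorem 6.3]{Fujino}. If $X$ is smooth and projective, $D$ is reduced with simple normal crossings, and $g:X\to\PP^e$ is a morphism, then $g_*\cO_X(K_X+D)\otimes\cO(n)$ has no higher cohomology for $n\ge1$. By Castelnuovo--Mumford regularity \cite[Theorem 1.8.3]{Lazarsfeld}, it follows that
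\begin{equation}\label{eq:gg}
g_*\cO_X(K_X+D)\otimes\cO(e+1)\quad\text{is globally generated.}
\end{equation}
What matters is that the twist depends only on $e$.

\subsection{Large sets of integer points}\label{sec:large}
Fix a sequence $H_j\to\infty$ and a non-principal ultrafilter on the indices $j$. ``Almost all $j$'' refers to this ultrafilter. Let $F$ be the set of sequences $(a_j)$ of rational numbers with $h(a_j)=O(\log H_j)$, two sequences being identified if they agree for almost all $j$. Then $F$ is a field in which no sum of nonzero squares vanishes.

A sequence of sets $A_j\subset\Z^n\cap[-H_j,H_j]^n$ defines a subset $A\subset F^n$, consisting of the sequences with $a_j\in A_j$ for almost all $j$. We call $A$ \emph{large} if, for some $\eta>0$, we have $\#A_j\ge H_j^\eta$ for almost all $j$. If $W\subset\Aff^n_F$ is Zariski closed, then $A\cap W$ is a set of the same kind, obtained by imposing the equations of $W$ index by index.

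If $A$ is large, there is a minimal closed set $W\subset\Aff^n_F$ for which $A\cap W$ is large. We call such a $W$ a \emph{carrier} of $A$. A finite union of sets that are not large is not large, so $W$ is irreducible and has positive dimension. By minimality, every large subset of $A\cap W$ is Zariski dense in $W$. In particular $W(F)$ is dense, so $W$ is geometrically irreducible.

\begin{proposition}\label{prop:carrier}
A carrier has no logarithmic volume form.
\end{proposition}

\begin{proof}
Suppose that the carrier $W$ has one. Let $m=\dim W$, and let $\eta$ be an exponent of largeness for $A\cap W$. Choose a resolution $\widetilde W\to W$ with $\widetilde W$ closed in $\Aff^n\times\PP^{n'}$. These data and the form are defined over a finitely generated field $K\subset F$.

Choose a smooth closed subvariety $B\subset\Aff^s_\Q$ with function field $K$, and a closed subvariety $\mathcal W\subset B\times\Aff^n\times\PP^{n'}$, smooth over $B$, whose generic fibre is $\widetilde W$. Let $t=(t_1,\dots,t_e)$ be regular functions on $B$ forming a transcendence basis of $K$. The inclusion $K\subset F$ is a point $b=(b_j)\in B(F)$ lying over the generic point of $B$. For some $C_0$ and almost all $j$,
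\begin{equation}\label{eq:C0}
h(b_j),\ h(t(b_j))\le C_0\log H_j .
\end{equation}

\emph{Step 1: congruent points.} Put $\theta=\eta/(2n+2n')$. Choose primes $q_j\in[H_j^\theta,2H_j^\theta]$ that divide no denominator of $b_j$, which is possible by \eqref{eq:C0}. Outside a proper closed subset, the points of $A\cap W$ lift uniquely to $\widetilde W$. The space $\Aff^n\times\PP^{n'}$ has $O(H_j^{\eta/2})$ points modulo $q_j$. Hence there is a large set $A'\subset A\cap W$ whose lifts all have the same reduction modulo $q_j$.

\emph{Step 2: an effective divisor.} Fix $k\ge3$. Let $V$ be the $k$-fold fibre power of $\mathcal W$ over $B$. Its diagonal is smooth of codimension $c=m(k-1)$. Let $V'\to V$ be the blow-up of the diagonal. Take a good compactification $(X,D)$ of $V'$ on which $t$ extends to a morphism $g:X\to\PP^e$. Let $E\subset X$ be the closure of the exceptional divisor, and put $L=g^*\cO(1)$.

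The generic fibre of $g$ is a good compactification of the blow-up of $\widetilde W^k$ along its diagonal. The product of $k$ copies of our form is a logarithmic volume form on it. So $g_*\cO_X(K_X+D)\ne0$, and by \eqref{eq:gg} the divisor $K_X+D+(e+1)L$ has a nonzero section. On the generic fibre this section is a form of top degree that is regular on the blow-up. Such a form is pulled back from $\widetilde W^k$, so it vanishes to order at least $c-1$ along $E$. Thus $K_X+D+(e+1)L-(c-1)E$ is linearly equivalent to an effective divisor. Off a proper closed subset of $X$ we therefore have
\begin{equation}\label{eq:lower}
h_{K_X+D}(P)\ge(c-1)h_E(P)-(e+1)h(g(P))-O(1).
\end{equation}

\emph{Step 3: the contradiction.} A $k$-tuple from $A'$ that is not on the diagonal gives a point $P=(P_j)$ of $V'(F)$ above $b$. Since $(A')^k$ is dense in $W^k$ and $b$ is generic, we can make $P$ avoid any given proper closed subset of $X$.

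Fix an ample bundle $\mathcal A$ on $X$. On a dense open set, the projective coordinates of $P$ are fixed rational functions of $b$ and of the $k$ points of $A'$. So there $h_{\mathcal A}(P_j)\le C_k\log H_j$, with $C_k$ independent of the tuple. Choose $P$ in this open set so that \eqref{eq:lower} holds, and so that Theorem~\ref{thm:vojta} holds with $\eps=1/C_k$.

The map $V'\to\Aff^s\times\Aff^{nk}$ is proper, and the last $nk$ coordinates of $P_j$ are integers. So, apart from a fixed finite set of primes, $P_j$ meets $D$ only at primes dividing a denominator of $b_j$. Hence
\[
N_D^{(1)}(P_j)\le C_0\log H_j+O(1).
\]
At the prime $q_j$ the point $P_j$ is integral on $V$ and reduces into the diagonal. Hence $h_E(P_j)\ge\log q_j-O(1)$. Combining these bounds with \eqref{eq:C0}, \eqref{eq:lower} and Theorem~\ref{thm:vojta} gives
\[
(c-1)\theta\log H_j\le\big((e+2)C_0+1\big)\log H_j+O(1)
\]
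for almost all $j$. The numbers $\theta$, $e$ and $C_0$ do not depend on $k$, so this is false when $k$ is large.
\end{proof}

\subsection{Counting in fibres}
The next lemma is a standard form of adjunction.

\begin{lemma}\label{lem:adjunction}
Let $V$ be a smooth affine variety over a subfield $K_0\subset F$, and suppose that $V$ has a logarithmic volume form. Let $W\subset V_F$ be a geometrically irreducible closed subvariety containing an $F$-point that lies over the generic point of $V$. Then $W$ has a logarithmic volume form.
\end{lemma}

\begin{proof}
Let $n=\dim V$ and $m=\dim W$, and let $\overline V$ be a good compactification of $V$. Choose a good compactification of a resolution of $W$ on which the map to $\overline V$ is a morphism. Spread it out over a smooth $K_0$-variety $T$. We obtain a smooth projective morphism $\pi:\mathcal X\to T$, a relative normal crossings divisor $\mathcal D$, and a morphism $\phi:\mathcal X\to\overline V$ taking $\mathcal X\setminus\mathcal D$ into $V$. By hypothesis $\phi$ is dominant.

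The form on $V$ pulls back to a section of $\Omega^n_{\mathcal X}(\log\mathcal D)$. Since $\pi$ has relative dimension $m$, there is a natural quotient map
\[
\Omega^n_{\mathcal X}(\log\mathcal D)\longrightarrow\pi^*\Omega_T^{n-m}\otimes\Omega^m_{\mathcal X/T}(\log\mathcal D).
\]
At a general point, $d\phi$ is surjective and is injective on the tangent space of the fibre of $\pi$. So our section has nonzero image. Trivialize $\Omega_T^{n-m}$ at the generic point of $T$. A nonzero component of the image is the required form.
\end{proof}

\begin{theorem}\label{thm:fibres}
Let $M\subset\Aff^n$ be a closed subvariety over $\Q$, and let $f$ be a polynomial map on $M$ with rational coefficients. Suppose that the generic fibre of $f$ over its image is smooth and has a logarithmic volume form. Then for every $\eps>0$ there is a polynomial $G$ over $\Q$, not identically zero on $M$, such that
\[
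\#\{x\in M\cap\Z^n:\ |x|\le H,\ f(x)=y,\ G(x)\ne0\}\ll H^\eps
\]
uniformly in $y$ and $H\ge1$.
\end{theorem}

\begin{proof}
Suppose that this fails for some $\eps$. List the polynomials over $\Q$ that are not identically zero on $M$ as $G_1,G_2,\dots$. For each $j$ there are $H_j$ and $y_j$ such that the set $A_j$ counted above, with $G=G_1\cdots G_j$, has more than $jH_j^\eps$ elements. Then $H_j\to\infty$, the set $A$ is large, and each of its points lies over the generic point of $M$.

The point $(y_j)$ embeds the function field $K_0$ of the image of $f$ into $F$. If $V$ is the generic fibre of $f$, then $A\subset V(F)$. A carrier of $A$ therefore satisfies the hypotheses of Lemma~\ref{lem:adjunction}. This contradicts Proposition~\ref{prop:carrier}.
\end{proof}

\subsection{Curves on the sphere}
From now until \S\ref{sec:proofcaps} we take $d=3$. The following lemma is the place where definiteness of the quadratic form enters the proof of Theorem~\ref{thm:L6}.

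\begin{lemma}\label{lem:zeros}
Let $A\subset\vE_\lambda$ be nonempty. Let $G$ be a complex polynomial of degree at most $\delta$ that does not vanish identically on $S_\lambda^k$. Then $G$ has $O_{\delta,k,\eps}(\lambda^\eps(\#A)^{k-1})$ zeros in $A^k$.
\end{lemma}

\begin{proof}
Let $k=1$. The polynomials of degree at most $\delta$ that vanish at all the zeros of $G$ in $A$ form the kernel of an integer matrix. By Cramer's rule this kernel has a basis with integer coefficients of size $\lambda^{O_\delta(1)}$. Some member of the basis is not identically zero on $S_\lambda$, and we may replace $G$ by it.

If the bound fails, take a sequence of counterexamples and put $H_j=\lambda_j$. We obtain a large set lying on a curve in $S_\lambda$ over $F$, where now $\lambda=(\lambda_j)$. Its carrier $W$ is a geometrically irreducible affine curve. Suppose that the normalization of $W$ has genus $g$ and $\nu\ge1$ geometric points at infinity. Then it has $g+\nu-1$ independent logarithmic volume forms. By Proposition~\ref{prop:carrier} we have $g=0$ and $\nu=1$, so the normalization is $\Aff^1_F$. Thus there is a non-constant $x(t)\in F[t]^3$ with $x(t)\cdot x(t)=\lambda$. Its leading coefficient is a nonzero vector $v\in F^3$ with $v\cdot v=0$, which is impossible.

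For $k>1$, choose $p\in S_\lambda(\C)$ such that $G(\cdot,p)$ is not identically zero on $S_\lambda^{k-1}$. By induction, $O(\lambda^\eps(\#A)^{k-2})$ points $a\in A^{k-1}$ have $G(a,p)=0$. For every other $a$, the case $k=1$ applies to $G(a,\cdot)$.
\end{proof}

\section{The sixth moment}\label{sec:L6}

\subsection{The variety of chains}
Fix $k\ge2$. A \emph{chain} is a tuple
\[
(x_0;\ x_1,y_1,z_1;\ \dots;\ x_k,y_k,z_k)\in S_\lambda^{3k+1}.
\]
Let $M\subset\Aff^{9k+3}$ be the closure of the set of all chains with $\lambda\ne0$. It is irreducible, and $\lambda=|x_0|^2$ is a function on it. Define
\[
f=(\lambda,x_0,x_k,s_1,\dots,s_k),\qquad s_i=x_{i-1}+x_i+y_i+z_i .
\]

\begin{proposition}\label{prop:chain}
The generic fibre of $f$ is smooth and has a logarithmic volume form.
\end{proposition}

Let $\Theta$ be an effective $\Q$-divisor on a smooth variety $\mathcal Y$. Recall that $(\mathcal Y,\Theta)$ is \emph{log canonical} if, on a log resolution $\pi:\mathcal Y'\to\mathcal Y$, all coefficients of $K_{\mathcal Y'}-\pi^*(K_{\mathcal Y}+\Theta)$ are at least $-1$. A product of log canonical pairs is log canonical. We also use inversion of adjunction \cite{Kawakita}: if $D$ is a smooth divisor not contained in $\Theta$, and $(D,\Theta|_D)$ is log canonical near a point, then so is $(\mathcal Y,D+\Theta)$.

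\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Smoothness holds because $M$ is smooth where $\lambda\ne0$. For the rest we may work over an algebraic closure of $\Q(\lambda)$. Write $S=S_\lambda$. Then $f$ becomes a dominant map
\[
S^{3k+1}\longrightarrow B=S\times S\times(\Aff^3)^k .
\]
The area form
\begin{equation}\label{eq:area}
\omega(x)=\frac{dx^{(1)}\wedge dx^{(2)}}{x^{(3)}}
\end{equation}
is regular and nowhere zero on $S$. On the closure $\overline S=\{X\cdot X=\lambda T^2\}\subset\PP^3$, where $x=X/T$, it has a double pole along the conic $T=0$.

Let $\Xi$ be the product of the area forms of all $3k+1$ factors. We will show that $\Xi$ has at most a simple pole along every divisor that dominates $B$, on any smooth birational model of $S^{3k+1}$. Dividing $\Xi$ by a volume form on $B$ then gives a logarithmic volume form on the generic fibre.

\emph{Step 1: the circles.} For $y,z\in S$ put $u=y+z$, $w=y-z$ and $\rho=\sqrt{u\cdot u}$. The equations of $S\times S$ become
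\[
u\cdot w=0,\qquad |u|^2+|w|^2=4\lambda .
\]
Up to a constant, $\omega(y)\wedge\omega(z)$ is the quotient of $d^3u\wedge d^3w$ by the differentials of these two equations. Let $w_1,w_2,w_3$ be the coordinates of $w$ in an orthonormal frame that depends algebraically on $u$ and has third vector $u/\rho$. The first equation is $\rho w_3=0$, and the second then prescribes $w_1^2+w_2^2$. Hence
\[
\omega(y)\wedge\omega(z)=\text{const}\cdot\frac{d^3u}{\rho}\wedge\dlog\tau,\qquad \tau=w_1+\sqrt{-1}\,w_2 .
\]
Apply this to each pair $y_i,z_i$, for which $u_i=s_i-x_{i-1}-x_i$. In a finite extension of the function field we get
\begin{equation}\label{eq:Xi}
\Xi=\text{const}\cdot\beta\wedge\dlog\tau_1\wedge\dots\wedge\dlog\tau_k,
\end{equation}
where
\[
\beta=\frac{\omega(x_0)\wedge\dots\wedge\omega(x_k)\wedge d^3s_1\wedge\dots\wedge d^3s_k}{\rho_1\cdots\rho_k},\qquad \rho_i^2=|s_i-x_{i-1}-x_i|^2 .
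\]

\emph{Step 2: the poles of $\beta$.} Regard $(x_0,\dots,x_k,s_1,\dots,s_k)$ as a point of
\[
\mathcal Y=S\times\overline S^{\,k-1}\times S\times(\Aff^3)^k ,
\]
which is proper over $B$. Write $x_i=X_i/T_i$ with $T_0=T_k=1$, and let $D_i=\{T_i=0\}$ for $0<i<k$. Then $\rho_i^2=Q_i/(T_{i-1}T_i)$, where
\[
Q_i=(|s_i|^2+2\lambda)T_{i-1}T_i-2s_i\cdot(T_iX_{i-1}+T_{i-1}X_i)+2X_{i-1}\cdot X_i .
\]
The square $\beta^2$ is a rational section of $2K_{\mathcal Y}$. Along $D_i$ it acquires a pole of order four from $\omega(x_i)^2$, and a simple zero from each of $\rho_i^{-2}$ and $\rho_{i+1}^{-2}$. So its divisor is $-2\Theta$, where
\[
\Theta=\sum_{0<i<k}D_i+\frac12\sum_{i=1}^k\operatorname{div}Q_i .
\]

We claim that $(\mathcal Y,\Theta)$ is log canonical. Fix a point of $\mathcal Y$. Let $I$ be the set of $i$ for which $D_i$ contains it, and let $\mathcal Y_I=\bigcap_{i\in I}D_i$. By repeated inversion of adjunction, it suffices to prove that $\frac12\sum\operatorname{div}Q_i$ restricts to a log canonical divisor on $\mathcal Y_I$ near the point.

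Parametrize the conic at infinity by $X=(1-\zeta^2,\sqrt{-1}(1+\zeta^2),2\zeta)$. After a rotation we may assume that $\zeta$ is finite at all the relevant points. As local coordinates on $\mathcal Y_I$ take $\zeta_i$ for $i\in I$, two coordinates of $x_i$ for $i\notin I$, and all the $s_i$. For each $i$ such that $Q_i$ vanishes at our point, there are three cases.
\begin{enumerate}
\item Neither $i-1$ nor $i$ lies in $I$. Then $Q_i$ is a unit times $|u_i|^2$. We replace the coordinates $s_i$ by $u_i$.
\item Exactly one of them lies in $I$, say $i$. Then $Q_i$ restricts to a unit times $X_i\cdot(x_{i-1}-s_i)$. Since $X_i\ne0$, we may replace one coordinate of $s_i$ by $Q_i$.
\item Both lie in $I$. Then $Q_i$ restricts to $2X_{i-1}\cdot X_i=-4(\zeta_i-\zeta_{i-1})^2$. We replace $\zeta_i$ by $\zeta_i-\zeta_{i-1}$.
\end{enumerate}
These substitutions are triangular, so they can be made together. Afterwards the divisors $\frac12\operatorname{div}Q_i$ involve disjoint sets of coordinates. Each is a quadric cone in $\Aff^3$ with coefficient $\frac12$, or a coordinate hyperplane with coefficient $\frac12$ or $1$. Each of these is log canonical, as one sees for the cone by blowing up its vertex. The claim follows.

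\emph{Step 3: conclusion.} Let $\mathcal Y'\to\mathcal Y$ be a log resolution of $\Theta$. By Step 2, the poles of $\beta^2$ on $\mathcal Y'$ have order at most two, and they lie on a divisor with normal crossings. So near any point of $\mathcal Y'$ we can write
\[
\beta^2=g\,(\dlog t_1\wedge\dots\wedge\dlog t_{5k+2})^2,
\]
with $g$ regular there and with rational functions $t_i$.

Let $v$ be the valuation of a divisor dominating $B$ on a model of $S^{3k+1}$. It is trivial on the function field of $B$. Since $\mathcal Y'\to B$ is proper, $v$ has a centre on $\mathcal Y'$. Using the above expression at this centre, we have $v(g)\ge0$. By \eqref{eq:Xi}, in a finite extension of the function field, $\Xi$ is a constant times $\sqrt g$ times a wedge product of logarithmic differentials. Such a wedge product has at most a simple pole along any divisor. Finally, in a finite extension the quantity $1+\operatorname{ord}_v\Xi$ is multiplied by the ramification index, so its sign does not change. Hence $\operatorname{ord}_v\Xi\ge-1$.
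\end{proof}

A polynomial that is not identically zero on $M$ vanishes on $S_\lambda^{3k+1}$ for only finitely many $\lambda$. So Theorem~\ref{thm:fibres} gives the following.

\begin{corollary}\label{cor:chains}
Let $k\ge2$ and $\eps>0$. There is a polynomial $G$, not identically zero on $S_\lambda^{3k+1}$ for any large $\lambda$, with the following property. For any prescribed $x_0,x_k,s_1,\dots,s_k$, the number of chains in $\vE_\lambda^{3k+1}$ with $G\ne0$ is $O(\lambda^\eps)$.
\end{corollary}

\subsection{Counting quadruples}

\begin{proposition}\label{prop:quad}
For any $A\subset\vE_\lambda$ and any finite $\Sigma\subset\Z^3$,
\[
J:=\#\{(x,x',y,z)\in A^4:x+x'+y+z\in\Sigma\}\ll\lambda^\eps\big(\#A\cdot\#\Sigma+(\#A)^3\big).
\]
\end{proposition}

\begin{proof}
We may assume that $J>0$ and that $\lambda$ is large. Put $N=\#A$ and $\Delta=J/(4N)$.

We first find a nonempty $A_0\subset A$ such that each $x\in A_0$ has at least $\Delta$ \emph{continuations}, meaning triples $(x',y,z)\in A_0\times A\times A$ with $x+x'+y+z\in\Sigma$. Start from $A_0=A$, and delete the points with fewer than $\Delta$ continuations one at a time. By the symmetry between $x$ and $x'$, each deletion destroys fewer than $2\Delta$ of the quadruples with $x,x'\in A_0$. So at least $J/2$ of them survive.

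Fix an integer $k\ge\max(2,1/\eps)$, and let $G_k=G$ be given by Corollary~\ref{cor:chains}. For $i=k,\dots,1$, obtain $G_{i-1}$ from $G_i$ by substituting a complex point of $S_\lambda^3$ for $(x_i,y_i,z_i)$. Choose this point so that $G_{i-1}$ is not identically zero on $S_\lambda^{3i-2}$. By Lemma~\ref{lem:zeros} there is a constant $C$ with two properties. First, $G_0$ has at most $C\lambda^\eps$ zeros in $A$. Second, if $G_{i-1}$ is nonzero at a partial chain, then $G_i$ vanishes on at most $C\lambda^\eps N^2$ of its extensions by a triple from $A^3$.

If $\Delta\le2C\lambda^\eps N^2$, then $J\ll\lambda^\eps N^3$ and we are done. Otherwise $\#A_0\ge\Delta/N^2>C\lambda^\eps$, so we can fix $x_0\in A_0$ with $G_0(x_0)\ne0$. Now build a chain one triple at a time. At the $i$-th step, at least $\Delta/2$ continuations of $x_{i-1}$ keep $G_i\ne0$. This gives at least $(\Delta/2)^k$ chains that start at $x_0$, have $G\ne0$, and have $x_k\in A$ and all $s_i\in\Sigma$. By Corollary~\ref{cor:chains},
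\[
(\Delta/2)^k\ll\lambda^\eps N(\#\Sigma)^k .
\]
Since $N\ll\lambda$ and $k\ge1/\eps$, we get $\Delta\ll\lambda^{2\eps}\#\Sigma$. Thus $J\ll\lambda^{2\eps}N\,\#\Sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:L6}}
Let $A\subset\vE_\lambda$ with $A=-A$, and put $N=\#A$. We count the solutions of $\mu_1+\dots+\mu_6=0$ in $A$.

A vector $u\ne0$ has $O(\lambda^\eps)$ representations as $y+z$ with $y,z\in\vE_\lambda$, by Lemma~\ref{lem:zeros} applied to $2u\cdot y-|u|^2$. Hence there are $O(\lambda^\eps N^2)$ quadruples in $A$ with sum zero. So $O(\lambda^\eps N^3)$ solutions have $\mu_5+\mu_6=0$.

In the remaining solutions, $(\mu_1,\dots,\mu_4)$ determines $(\mu_5,\mu_6)$ up to $O(\lambda^\eps)$ choices. Moreover $\mu_1+\dots+\mu_4$ lies in $\Sigma=A+A$, and $\#\Sigma\le N^2$. By Proposition~\ref{prop:quad} there are $O(\lambda^{2\eps}N^3)$ such solutions.

Expanding the sixth power, we conclude that for any $A\subset\vE_\lambda$,
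\begin{equation}\label{eq:flat}
\Big\|\sum_{\mu\in A}c(\mu)e^{i\mu\cdot x}\Big\|_6\ll\lambda^\eps(\#A)^{1/2}\max_{\mu\in A}|c(\mu)| .
\end{equation}
Now let $\psi$ be normalized. The terms with $|c(\mu)|\le1/\lambda$ contribute $O(1)$ to $\|\psi\|_\infty$. Divide the others into $O(\log2\lambda)$ classes, in each of which $|c(\mu)|$ varies by a factor of at most two. By \eqref{eq:flat} each class contributes $O(\lambda^\eps)$ to $\|\psi\|_6$. This proves the first assertion.

The bound for $p>6$ follows by interpolation with $\|\psi\|_\infty\le N_\lambda^{1/2}\ll\lambda^{1/4+\eps}$. The bound \eqref{eq:sets} follows from H\"older's inequality. \qed

\begin{remark}\label{rem:sharp}
Let $\lambda=q^2n$ with $n\not\equiv0,4,7\pmod8$, and take
\[
\psi(x)=N_n^{-1/2}\sum_{\mu\in\vE_n}e^{iq\mu\cdot x}.
\]
Let $\Omega$ be the set where $qx$ lies within $n^{-1/2}$ of the origin of $\TT^3$. Its volume is comparable to $n^{-3/2}$, and $|\psi|^2\gg n^{1/2-\eps}$ on it. So the exponent $2/3$ in \eqref{eq:sets} is optimal at every scale. The case $q=1$ shows that the $L^p$ exponents are optimal.
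\end{remark}

\section{Lattice points in caps and bands}\label{sec:caps}

\subsection{Norms of logarithmic forms}
Let $(X,D)$ be a good compactification of an $n$-dimensional variety $U$ over $\Q$. For each place $v$ of $\Q$, put continuous norms $\|\cdot\|_v$ on $\Omega^1_X(\log D)$ and on its determinant $K_X+D$, over the compact space $X(\Q_v)$. For all but finitely many $v$ we take the norms given by a fixed integral model. Below, $c_v$ denotes constants that are independent of the point and equal to $1$ for all but finitely many $v$. We have
\[
\|\alpha_1\wedge\dots\wedge\alpha_n\|_v\le c_v\prod_i\|\alpha_i\|_v .
\]
If $\Xi$ is a form of top degree that is regular and nonzero at $P\in U(\Q)$, then \cite[\S2.7]{BG}
\begin{equation}\label{eq:metric}
h_{K_X+D}(P)=-\sum_v\log\|\Xi(P)\|_v+O(1).
\end{equation}

\begin{lemma}\label{lem:df}
Let $f_1,\dots,f_s$ be regular functions on $U$ with no common zero. Suppose that $(f_1:\dots:f_s)$ extends to a morphism $X\to\PP^{s-1}$. Then for all $P\in U(\Q)$ and all $i$ and $v$,
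\[
\|df_i(P)\|_v\le c_v\max_j|f_j(P)|_v .
\]
\end{lemma}

\begin{proof}
Let $X_j\subset X$ be the open set where the $j$-th homogeneous coordinate is nonzero. On $X_j$ the ratio $f_i/f_j$ is regular, and $f_j$ has zeros and poles only on $D$. So
\[
\frac{df_i}{f_j}=d\Big(\frac{f_i}{f_j}\Big)+\frac{f_i}{f_j}\dlog f_j
\]
is a regular section of $\Omega^1_X(\log D)$ on $X_j$. It is bounded on the compact subset of $X_j(\Q_v)$ where the $j$-th coordinate is the largest. For all but finitely many $v$ it extends to the integral model of $X_j$, and then the bound is $1$.
\end{proof}

\subsection{Boxes}

\begin{proposition}\label{prop:box}
Let $e_1,e_2,e_3$ be an orthonormal basis of $\R^3$. Let $I_1,I_2$ be intervals of lengths $a_1,a_2\in[1,4\sqrt\lambda]$, and let $a_3\ge1$. Then
\[
\#\{\mu\in\vE_\lambda:\ \mu\cdot e_1\in I_1,\ \mu\cdot e_2\in I_2,\ |\mu\cdot e_3|\ge a_3\}\ll\lambda^\eps\Big(1+\frac{a_1a_2}{a_3}\Big).
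\]
\end{proposition}

\begin{proof}
We may take $\eps<1/2$ and $\lambda$ large. Cut $I_1$ into $\lceil\lambda^\eps a_1a_2/a_3\rceil$ equal parts, and from now on let $a_1$ denote the length of one part. Then
\begin{equation}\label{eq:small}
a_1\gg\lambda^{-1},\qquad a_1a_2/a_3\le\lambda^{-\eps}.
\end{equation}
Let $A$ be the set of lattice points in one of the resulting boxes. It suffices to show that $\#A\ll\lambda^\eps$.

Put $L=\lambda^4$. Let $v_1,v_2$ be any integer vectors with $|v_j-Le_j|\le\lambda$. For $\mu,\mu'\in A$ we have
\begin{equation}\label{eq:forms}
|v_j\cdot(\mu-\mu')|\ll La_j\quad(j=1,2),\qquad|\det(v_1,v_2,\mu)|\gg L^2a_3 .
\end{equation}

Fix an integer $k\ge48/\eps$. Let $U$ be the variety of tuples $(v_1,v_2,x_0,\dots,x_k)$ of vectors in $\Aff^3$ such that $|x_0|^2=\dots=|x_k|^2\ne0$, and such that both of the vectors
\[
\phi_j=(\phi_{j,1},\dots,\phi_{j,k}),\qquad\phi_{j,i}=v_j\cdot(x_i-x_0)\qquad(j=1,2)
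\]
are nonzero. It is smooth and irreducible. Choose a good compactification $(X,D)$ for which Lemma~\ref{lem:df} applies to each of the tuples $(1,v_1,v_2,x_0)$, $x_1,\dots,x_k$, $\phi_1$ and $\phi_2$. With $\omega$ as in \eqref{eq:area}, the form
\[
\Xi=d^3v_1\wedge d^3v_2\wedge d^3x_0\wedge\omega(x_1)\wedge\dots\wedge\omega(x_k)
\]
is regular and nowhere zero on $U$. The first nine differentials annihilate $dv_1$, $dv_2$, $dx_0$ and $d|x_i|^2$. So in this product we may replace $\omega(x_i)$ by
\begin{equation}\label{eq:two}
\pm\frac{dx_i^{(a)}\wedge dx_i^{(b)}}{x_i^{(c)}}\qquad\text{or by}\qquad\frac{d\phi_{1,i}\wedge d\phi_{2,i}}{\det(v_1,v_2,x_i)},
\end{equation}
where $(a,b,c)$ is any permutation of $(1,2,3)$.

Suppose that $P=(v_1,v_2,\mu_0,\dots,\mu_k)$ lies in $U$, with $v_1,v_2$ as above and all $\mu_i\in A$. At a prime $p$, use the first expression in \eqref{eq:two}, taking for $x_i^{(c)}$ the $p$-adically largest coordinate of $\mu_i$. All coordinates of $P$ are integers, so Lemma~\ref{lem:df} gives
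\[
\|\Xi(P)\|_p\le c_p\prod_{i=1}^k|\mu_i|_p\le c_p .
\]
At the real place, use the second expression. By Lemma~\ref{lem:df}, \eqref{eq:forms} and \eqref{eq:small},
\[
\|\Xi(P)\|_\infty\ll L^9\Big(\frac{a_1a_2}{a_3}\Big)^k\le\lambda^{36-k\eps}\le\lambda^{-12}.
\]
So by \eqref{eq:metric},
\begin{equation}\label{eq:twelve}
h_{K_X+D}(P)\ge12\log\lambda-O(1).
\end{equation}

On the other hand, apart from a fixed finite set of primes, $P$ meets $D$ only at primes that divide $\lambda$, or all entries of $\phi_1$, or all entries of $\phi_2$. These entries are $O(\lambda^{9/2})$, so $N_D^{(1)}(P)\le10\log\lambda+O(1)$. Also $h_{\mathcal A}(P)\ll_k\log\lambda$ for a fixed ample $\mathcal A$. Theorem~\ref{thm:vojta}, with a small enough parameter, therefore gives a proper closed set $Z\subset X$, depending only on $k$, off which
\[
h_{K_X+D}(P)\le11\log\lambda+O(1).
\]
Comparing with \eqref{eq:twelve}, we see that $P\in Z$ once $\lambda$ is large.

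Choose a polynomial $G$ that is not identically zero on $U$, vanishes on $Z\cap U$, and is divisible by $\phi_{1,1}\phi_{2,1}$. We have shown that $G(v_1,v_2,\cdot)$ vanishes on $A^{k+1}$ for every admissible pair $v_1,v_2$. For large $\lambda$, the polynomial $G$ is not identically zero on $\Aff^6\times S_\lambda^{k+1}$, and the admissible pairs contain a grid of side larger than $\deg G$. So for some admissible pair, $G(v_1,v_2,\cdot)$ is not identically zero on $S_\lambda^{k+1}$. Lemma~\ref{lem:zeros} now gives $(\#A)^{k+1}\ll\lambda^\eps(\#A)^k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:caps}}\label{sec:proofcaps}
We may assume that $\lambda$ is large. In (i) we may also assume that $Y\le\frac14\sqrt{\lambda/d}$, since otherwise the bound for $N_\lambda$ suffices. If the ball contains a point $\mu_0\in\vE_\lambda$, then all its points lie within $2Y$ of $\mu_0$.

For $d=3$, apply Proposition~\ref{prop:box} with $e_3=\mu_0/\sqrt\lambda$, $a_1=a_2=4Y$ and $a_3=\sqrt\lambda/2$.

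For $d\ge4$, permute the coordinates so that the first coordinate of $\mu_0$ has absolute value at least $\sqrt{\lambda/d}$. The last $d-3$ coordinates of a lattice point in the ball can be chosen in $O(Y^{d-3})$ ways. For each choice, the first three coordinates lie in a ball of radius $Y$, and on a sphere $S_{\lambda'}$ with $\lambda/(4d)\le\lambda'\le\lambda$. The case $d=3$ then gives (i).

For (ii), complete $e_1=e$ to an orthonormal basis. Only $O(1)$ points of $\vE_\lambda$ have both $|\mu\cdot e_2|<1$ and $|\mu\cdot e_3|<1$. For each of the others there is a power of two $a\in[1,\sqrt\lambda]$ with
\[
a\le\max(|\mu\cdot e_2|,|\mu\cdot e_3|)<2a .
\]
By symmetry we may suppose that the maximum is $|\mu\cdot e_3|$. Proposition~\ref{prop:box}, with $a_1=2Y$, $a_2=4a$ and $a_3=a$, bounds the number of such points in the band by $O(\lambda^\eps Y)$. Summing over $a$ finishes the proof. \qed

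\section{Massive irregularities}

\subsection{Proof of Theorem~\ref{thm:balls}}
Fix a non-negative Schwartz function $\chi$ on $\R^d$ that is at least $1$ on the unit ball, and whose Fourier transform is supported in the unit ball. Then
\begin{align*}
\frac1{\vol(B(y,r))}\int_{B(y,r)}|\psi|^2\dvol&\ll\int_{\R^d}\chi(x)|\psi(y+rx)|^2\,dx\\
&\ll\sum_{\substack{\mu,\nu\in\vE_\lambda\\|\mu-\nu|\le1/r}}|c(\mu)c(\nu)|
\le\max_\mu\#\big(\vE_\lambda\cap\Ball(\mu,1/r)\big).
\end{align*}
Theorem~\ref{thm:caps}(i) with $Y=1/r$ gives the upper bound.

Conversely, suppose that $\Ball(x_0,1/r)$ contains $n\ge1$ points of $\vE_\lambda$. Let $\psi$ have coefficient $n^{-1/2}$ at each of them. On $B(0,r)$ the real part of $e^{-ix_0\cdot x}\psi(x)$ is at least $n^{1/2}\cos1$, so $\mathcal M_d(\lambda,r)\gg n$. The sphere is covered by $O((r\sqrt\lambda)^{d-1})$ balls of radius $1/r$. Hence, when $N_\lambda>0$,
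\begin{equation}\label{eq:converse}
\mathcal M_d(\lambda,r)\gg1+\frac{N_\lambda}{(r\sqrt\lambda)^{d-1}} .
\end{equation}
For $d=3$ and $\lambda\not\equiv0,4,7\pmod8$ we have $N_\lambda\gg\lambda^{1/2-\eps}$, which gives the second assertion. \qed

\begin{remark}
Both terms in Theorem~\ref{thm:balls} are needed for $d\ge4$. By \eqref{eq:converse}, the second is attained up to $\lambda^\eps$ for every odd $\lambda$. For the first, take $\lambda=m^2+n$ with $n\equiv1\pmod4$, and let $r=n^{-1/2}$. The points of $\vE_\lambda$ with last coordinate $m$ lie in a ball of radius $1/r$, and there are $\gg r^{3-d+\eps}$ of them. For $d=3$, the same construction with $n$ a sum of two squares in many ways shows that $\lambda^\eps$ cannot be replaced by a constant.
\end{remark}

\subsection{Proof of Corollary~\ref{cor:geodesic}}
Write $\gamma=\{y+te:0\le t\le1\}$ with $|e|=1$. Using a one-dimensional majorant $\chi$ as above, we get
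\[
\int_0^1|\psi(y+te)|^2\,dt\ll\sum_{\substack{\mu,\nu\in\vE_\lambda\\|(\mu-\nu)\cdot e|\le1}}|c(\mu)c(\nu)|
\le\max_\mu\#\{\nu\in\vE_\lambda:|(\mu-\nu)\cdot e|\le1\}.
\]
The right-hand side is $O(\lambda^\eps)$ by Theorem~\ref{thm:caps}(ii). \qed

\end{document}
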